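# Free boundary Costa–Hoffman–Meeks surfaces of every genus at least two

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g\ge2$ we construct two non-congruent embedded free boundary minimal surfaces in the unit ball with genus $g$, exactly three boundary components, and antiprismatic symmetry of order $4(g+1)$. One of them has less area than the union of the equatorial disc and the critical catenoid, and converges to that union as $g\to\infty$. Such surfaces were previously known only for sufficiently large $g$.

## 1. Introduction

Let $\mathbb B$ be the unit ball in $\mathbb R^3=\mathbb C\times\mathbb R$, let $D$ be the equatorial disc, and let $C$ be the critical catenoid with vertical axis. If $T_*=1.1996\ldots$ solves $T\tanh T=1$, then
$$|D|+|C|=\pi(1+2/T_*)=2.667\ldots\pi .$$

**Previous results.** Ketover [K] constructed by min-max, for each $g\geq 1$, a free boundary minimal surface with dihedral symmetry and area below $|D|+|C|$. For *sufficiently large* $g$ it has genus $g$ and three boundary components, and it converges to $D\cup C$ as $g\to\infty$. A gap in this last part was filled in [CSW, Appendix D]. The other relevant results are these.

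* Kapouleas and Li [KL] obtained such surfaces by gluing, for large $g$.
* Franz and Schulz [FrS, §2] showed that Ketover's surface always has genus $g$ and *at most* three boundary components. Ketover had suggested excluding connected boundary by a uniqueness theorem for the disc, but that theorem is false in every positive genus [CFS].
* Carlotto, Schulz and Wiygul [CSW] constructed, for large $g$, a second surface with the same topology and symmetry group as the Kapouleas–Li surface. On numerical evidence they conjectured that both families exist down to genus two [CSW, §7].
* Karpukhin, Kusner, McGrath and Stern [KKMS] realised every topological type, but by a different family of surfaces, with area below $2\pi$.

We remove the large-genus hypothesis for both families.

**Theorem.** *For every integer $g\ge2$ there are connected, properly embedded free boundary minimal surfaces $\Sigma_g,\Sigma_g'\subset\mathbb B$ with the following properties.*

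1. *Each has genus $g$ and exactly three boundary components. The symmetry group of each is the antiprismatic group of order $4(g+1)$.*
2. *Each meets $D$ in exactly $g+1$ diameters, and its parts above and below $D$ are radial graphs.*
3. *$|\Sigma_g|<|D|+|C|$ and $|\Sigma_g|<|\Sigma_g'|$. In fact $|\Sigma_2|<2.45\pi$, $|\Sigma_2'|\ge2.46\pi$, and $|\Sigma'_g|\ge2.68\pi$ for $g\ge3$.*
4. *$\Sigma_g\to D\cup C$ as varifolds as $g\to\infty$.*

Thus all the conclusions of [K, Theorem 1.1] and of [CSW, Theorem 1.1] hold for every $g\ge2$. We do not treat $g=1$, and we do not claim that our surfaces coincide with those produced by min-max or gluing.

**Method.** We minimise the Dirichlet energy among equivariant maps in each conformal class. This gives a $C^1$ function $E$ on a two-dimensional moduli space, and we show that every critical point of $E$ yields an embedded minimal surface. Explicit estimates produce a curve on which $E$ is low, separating two points where $E$ is high. Then $\Sigma_g$ is a mountain pass and $\Sigma_g'$ is a local maximum.

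The reduction to moduli goes back to Douglas and Courant; see [FS, KKMS, PSW] for related ideas in the ball. The nodal argument in §3 adapts those of Radó and of Fraser–Schoen [FS]. The test map (6.2) is the analogue of Ketover's sweepout. The numerical inequalities involve only elementary functions and $\Gamma$, and can be checked on a calculator.

Besides textbook facts, we use one regularity theorem.

**(R)** [LP]. *Let $S$ be a compact Riemannian surface with boundary, and let $X\in H^1(S,\mathbb R^3)$ satisfy $|X|=1$ on $\partial S$. Suppose $\int_S\nabla X\cdot\nabla v=0$ for all $v\in H^1\cap L^\infty$ with $v\cdot X=0$ on $\partial S$. Then $X$ is smooth up to the boundary. In particular $\Delta X=0$, and $\partial_\eta X=\lambda X$ on $\partial S$ for some function $\lambda$, where $\eta$ is the outer conormal.*

For a harmonic $X$ with $|X|=1$ on $\partial S$, taking $v=\psi\times X$ shows that the hypothesis is equivalent to
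$$\int_S(X\times\nabla X)\cdot\nabla\psi=0\quad\text{for all }\psi\in C^\infty(S,\mathbb R^3).\tag{1.1}$$

## 2. The reduced energy

Put $n=g+1\ge3$, $\nu=1/n$ and $\alpha=\pi/(2n)$. The antiprismatic group $G$, of order $4n$, is generated by
$$R_A(w,z)=(\bar w,z),\qquad R_L(w,z)=(e^{2i\alpha}\bar w,-z),\qquad R_{A'}(w,z)=(e^{4i\alpha}\bar w,z).$$
Let $V=\{re^{i\theta}:r\ge0,\ 0\le\theta\le2\alpha\}$.

For $(a,b)\in\Omega=\{0<a<b<1\}$, let $P$ be the closed upper half $\zeta$-plane, viewed as a pentagon with sides
$$L=[-\infty,0],\quad A'=[0,a],\quad N=[a,b],\quad A=[b,1],\quad M=[1,\infty].$$
Let $O$ be the vertex $0$, and call $L,A,A'$ the *mirrors*. Form $S$ from $G\times P$ by identifying $(\gamma,p)$ with $(\gamma R_J,p)$ whenever $p$ lies on the mirror $J$. Each generator acts on $\mathbb C$ with determinant $-1$, so $S$ is orientable. It is a compact connected bordered Riemann surface.

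The element $R_L$ together with either $R_A$ or $R_{A'}$ generates $G$, while $H=\langle R_A,R_{A'}\rangle$ has index two. So all copies of $O$ coincide, the copies of $M$ form one boundary circle, and the copies of $N$ form two. Also $\chi(S)=(8n+1)-14n+4n=1-2n$. Hence $S$ has genus $g$ and three boundary components.

Let $\mathcal H=\mathcal H_w\oplus\mathcal H_z$ be the space of $G$-equivariant $H^1$ maps $X=(w,z):S\to\mathbb C\times\mathbb R$. Equivalently, these are the finite-energy maps on $P$ that send each mirror $J$ into the fixed set of $R_J$. Call $X$ *admissible* if $|X|=1$ on $M\cup N$, and set
$$Q(X)=\frac1\alpha\int_P|\nabla X|^2=\frac1{2\pi}\int_S|\nabla X|^2,\qquad E(a,b)=E(P)=\inf_{X\text{ admissible}}Q(X).$$
A conformal $X$ has area $\pi Q(X)$.

We use the standard fact that a positive eigenfunction of a scalar Steklov problem, possibly with Dirichlet conditions on part of the boundary, is a *ground state*. That is, the associated quadratic form is nonnegative, and this eigenfunction spans its kernel.

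**Lemma 1.** *There is exactly one minimiser $X=(w,z)$ with $w(P)\subset V$ and $z\ge0$ on $P$. It is smooth and harmonic on $S$, with $|X|<1$ in the interior and $\partial_\eta X=\lambda X$, $\lambda>0$. Either $z\equiv0$ or $z>0$ on $P\setminus L$. Moreover,*
$$E=\frac1\alpha\int_{M\cup N}\lambda,\qquad Q(Y)\ge\frac1\alpha\int_{M\cup N}\lambda|Y|^2\quad\text{for all }Y\in\mathcal H.\tag{2.1}$$

*Proof.* Admissible maps exist (one is written down in the proof of Lemma 4(ii)), so the direct method gives a minimiser. Define $\Phi(re^{i\theta})=re^{ih(\theta)}$, where $h$ is continuous and $\pi$-periodic, equals $\theta$ on $[0,2\alpha]$, and is affine on $[2\alpha,\pi]$. The map $\Phi:\mathbb C\to V$ is 1-Lipschitz, preserves the modulus, and preserves the three lines $\mathbb R$, $e^{i\alpha}\mathbb R$, $e^{2i\alpha}\mathbb R$. Replacing $(w,z)$ by $(\Phi(w),|z|)$ on $P$ gives a minimiser with the stated normalisation.

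If $v\in\mathcal H$ and $v\cdot X=0$ on $\partial S$, then the projection of $X+\varepsilon v$ onto $\mathbb B$ is admissible. So $Q(X+\varepsilon v)\ge Q(X)$. Averaging test fields over $G$, we see that (R) applies. As $G$ fixes no unit vector, $X$ is nonconstant. The maximum principle and Hopf's lemma for $|X|^2$ give $|X|<1$ and $\lambda>0$, and Green's formula gives the identity for $E$.

Put $B(Y)=Q(Y)-\alpha^{-1}\int_{M\cup N}\lambda|Y|^2$.

*The form $B$ on $\mathcal H_w$.* Applying $\Phi$, we can choose a first eigenfunction $v\in\mathcal H_w$ of the Steklov problem with weight $\lambda$ such that $v(P)\subset V$. If its eigenvalue were not $1$, then $\int\lambda\,v\cdot w=0$. But $v\cdot w\ge\frac12|v||w|$, and $|w|=1$ at the vertex $L\cap M$. So $v$ and $\partial_\eta v$ would vanish on a boundary arc, forcing $v\equiv0$. Hence $B\ge0$ on $\mathcal H_w$.

If $v\ne0$ is in the kernel, then so is $\Phi(v)$. The harmonic function $\operatorname{Re}(e^{-i\alpha}\Phi(v))$ is nonnegative on $P$, nonzero, and even across $L$. So it is positive on the interior of $L$, and $v$ does not vanish there. Evaluation at such a point embeds the kernel in $e^{i\alpha}\mathbb R$. Thus the kernel is $\mathbb Rw$.

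*The form $B$ on $\mathcal H_z$.* If $z\not\equiv0$, then $z>0$ on $P\setminus L$ by the maximum principle and Hopf's lemma, so $z$ is a ground state. If $z\equiv0$ and $v\in\mathcal H_z$ is smooth, then, because $w$ is in the kernel of $B$,
$$0\le Q\big(w\sqrt{1-\varepsilon^2v^2},\,\varepsilon v\big)-E=\varepsilon^2B(v)+O(\varepsilon^4).$$
This proves (2.1).

Any other minimiser $(w',z')$ lies in the kernel of $B$. So $w'$ is a multiple of $w$, and evaluation at $L\cap M$ gives $w'=\pm w$. Then $|z'|=z$ on $M\cup N$. Uniqueness of the normalised minimiser follows. ∎

From now on, "the minimiser" means this one.

**Lemma 2.** *$E\in C^1(\Omega)$, and the Hopf differential $\varphi=X_\zeta\cdot X_\zeta$ of the minimiser is*
$$\varphi=\frac{\alpha}{4\pi\,\zeta(\zeta-1)}\left(\frac{a(a-1)E_a}{\zeta-a}+\frac{b(b-1)E_b}{\zeta-b}\right).\tag{2.2}$$
*In particular, $X$ is weakly conformal at critical points of $E$.*

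*Proof.* On each side of $P$ the tangential and normal derivatives of $X$ are orthogonal, so $\varphi$ is real there. It is also holomorphic and integrable. It therefore extends to a rational function that is $O(\zeta^{-3})$ at infinity and has at most simple poles at $0,a,b,1$.

Identify nearby pentagons by diffeomorphisms that are supported near $a,b$ and are translations close to these points. We get a smooth family of quadratic forms on a fixed admissible set. By uniqueness and convergence of the energies, the minimiser depends continuously in $H^1$ on $(a,b)$. So $E$ is $C^1$, and $dE$ is the derivative of the form with the minimiser held fixed.

For a generating vector field $v$, this derivative is
$$-\frac8\alpha\operatorname{Re}\int_P\varphi\,v_{\bar\zeta}=\frac{4\pi}\alpha\sum_{p=a,b}v(p)\operatorname{Res}_p\varphi .$$
This determines the residues at $a$ and $b$, and hence $\varphi$. ∎

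## 3. Conformal minimisers are embeddings

**Proposition 3.** *If the minimiser $X$ is weakly conformal, then it embeds $S$ as a free boundary minimal surface of area $\pi E$ with properties 1 and 2 of the Theorem.*

*Proof.* **Step 1: $z\not\equiv0$.** Otherwise $w$ is a holomorphic or antiholomorphic proper map to the unit disc. Then $\arg w$ is monotone in the same sense along $N$ and along $M$. But $w(P)\subset V$, so $\arg w$ goes from $2\alpha$ to $0$ along $N$ and from $0$ to $\alpha$ along $M$, a contradiction.

**Step 2: the boundary and the side $L$.** Since $\lambda>0$, $X$ is an immersion along $\partial S$. Hopf's lemma gives $dz\ne0$ on the interior of $L$. So $X$ is an immersion there, and it maps $L$ bijectively onto the radius in the direction $e^{i\alpha}$.

Near $O$ use the coordinate $re^{i\vartheta}=e^{2i\alpha}\overline{\zeta^{1/(2n)}}$, on which $G$ acts as it does on $w$. The invariant function $\operatorname{Re}(we^{-i\vartheta})$ is at least $|w|/2$. So the first Fourier coefficient of $w$ is positive, and by equivariance $dw(O)$ is a positive multiple of the identity. Also $dz(O)=0$.

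On $\{z>0\}$ define $\Pi=w/z$ and $f=\operatorname{Im}\Pi$. By the above, $f\to+\infty$ as one approaches $L$ within $P$.

**Step 3: a nodal argument.** Glue the $2n$ copies of $P$ indexed by $H$ along $A$ and $A'$ only. This gives a closed annulus $\hat S$, which we place in a topological sphere. One of its boundary circles contains $2n$ copies of $L$. These are mapped, in cyclic order, to the radii whose arguments are the odd multiples of $\alpha$.

Let $F=\operatorname{Re}(\bar uw)-cz$ with $|u|=1$ and $c\in\mathbb R$. Every component $U$ of $\{F\ne0\}\subset\hat S$ meets a copy of $L$. Indeed, otherwise $F1_U$ vanishes on all these copies and satisfies $\int|\nabla (F1_U)|^2=\int\lambda (F1_U)^2$. Since $z$ is the ground state on $\hat S$, $F$ would be a multiple of $z$ on $U$, and hence everywhere. This is false on the copies of $L$.

The copies of $L$ on which $F>0$ are consecutive, and so are those on which $F<0$. Join the two groups by disjoint trees in the adjacent complementary disc. This enlarges $\{F>0\}$ and $\{F<0\}$ to disjoint path-connected subsets of the sphere. We deduce:

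* (a) $F$ has no interior zero at which $dF=0$.
* (b) Neither $N$ nor $M$ contains four successive points at which $F$ alternates in sign.

If either failed, we could join two positive points and two negative points by arcs that cross once, at the critical zero or just outside $\hat S$. Closing these arcs up in the two connected sets would give two closed curves on the sphere that cross exactly once.

By (a), $\Pi$ is a local diffeomorphism on $\{z>0\}\setminus\partial S$. Thus $X$ is an immersion everywhere.

**Step 4: injectivity in the interior.** We have $f\ge0$ on $P\setminus L$ and $f=0$ on $A$. Apply (b) with $F=z(f-c)$. It shows that $f$ is monotone along $M$, from $0$ to $\infty$.

The regular curve $\Pi(N)\subset V$ meets the line $e^{2i\alpha}\mathbb R$ orthogonally, and $2\alpha<\pi/2$. So, as we traverse $N$ from $b$ to $a$, $f$ is strictly increasing near $a$. By (b) it is then monotone on all of $N$. On $A'$ it is strictly monotone by (a), and it tends to $\infty$ at $O$.

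Hence, for almost every $c>0$, the set $\{f=c\}\subset P$ is a compact 1-manifold with exactly two boundary points. Since $\operatorname{Re}\Pi$ is strictly monotone along it, it has no closed components. So it is a single arc, on which $\Pi$ is injective. As $\Pi$ is open, it maps the interior of $P$ injectively into the interior of $V$.

The $H$-translates of the interior of $V$ are disjoint. So the local diffeomorphism $\Pi$ is injective on a dense open subset of $\{z>0\}\setminus\partial S$, and therefore on all of it. By symmetry and Step 2, $X$ is injective on the interior of $S$.

**Step 5: conclusion.** Suppose two boundary points have the same image. Both tangent planes contain the radial direction. If the planes differ, the two sheets cross along a curve entering the open ball, contrary to Step 4. If the planes agree, the sheets are disjoint minimal graphs over a common disc and are tangent at a point of its boundary, contrary to Hopf's lemma. So $X$ is an embedding, and property 2 holds.

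A symmetry of the image preserves the tangent plane at the origin, and hence the $n$ diameters. It therefore lies in the group of order $8n$ generated by $G$ and $z\mapsto-z$. This reflection is not a symmetry, because near the origin the surface is a nonflat graph over $D$. So the symmetry group is $G$. ∎

## 4. Degenerating pentagons

**Lemma 4.**

* (i) *$E>1$ on $\Omega$.*
* (ii) *$\limsup_{b\to1}\sup_aE(a,b)\le1$.*
* (iii) *For every $b_+<1$ there is $q_+<1$ such that $E_a<0$ whenever $b\le b_+$ and $a\ge q_+b$.*
* (iv) *Let $(a_k,b_k)$ be a sequence with $\sup b_k<1$, $\sup a_k/b_k<1$, $\limsup E<3$ and $|aE_a|+|bE_b|\to0$. Then a subsequence converges in $\Omega$.*

*Proof.* (i) For almost every $r\in(0,1)$, the curve $\{|X|=r\}\subset P$ has an odd number of endpoints on $L$. So one of its arcs joins $L$ to $A\cup A'$, and the image of that arc has length at least $\alpha r$. By the coarea formula, $X|_P$ has area at least $\alpha/2$. Hence $E\ge1$.

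Equality would make $X$ conformal, and so an immersion along $N$. The level arcs close to $N$ would then contribute additional area, a contradiction.

(ii) Let $w_0$ map $P$ anticonformally onto the sector $\{|w|\le1,\ \alpha\le\arg w\le2\alpha\}$, taking $L$ and $A'$ onto the radii of argument $\alpha$ and $2\alpha$. Then $Q(w_0)=1$. If $\chi=\pi/2$ on $A$ and $\chi=0$ on $L$, then $(w_0\cos\chi,\sin\chi)$ is admissible, with energy at most $(1+Q(\chi)^{1/2})^2$. A logarithmic cutoff about $\zeta=1$ makes $Q(\chi)\to0$ as $b\to1$.

(iii) Write $\zeta=b+(b-a)e^{s+i\vartheta}$ and $\Lambda=\log\frac{\min(b,1-b)}{b-a}$. Then $\Lambda\to\infty$ as $a/b\to1$, uniformly for $b\le b_+$. The strip $0<s<\Lambda$, $0<\vartheta<\pi$ has its long sides on $A$ and $A'$.

On this strip, $w$ has frequencies in $\nu+\mathbb Z$, $z$ has integer frequencies, and the mean $\bar z(s)$ of $z$ is affine. Since $|X|\le1$, we have $X=(0,\bar z)+O(e^{-\nu\Lambda/2})$ in $C^1$ on $|s-\Lambda/2|\le1$. Integrating $(\zeta-b)\varphi$ over the circle $s=\Lambda/2$ and using (2.2) gives
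$$-(b-a)E_a=\frac1\alpha\int_0^\pi\big(|X_s|^2-|X_\vartheta|^2\big)\,d\vartheta=\frac\pi\alpha(\bar z')^2+O(e^{-\nu\Lambda}).$$
It therefore suffices to show that $|\bar z'|\ge c/\Lambda$, with $c>0$ independent of $(a,b)$.

The maximum principle gives $z\le1-(\arg\zeta)/\pi$. So $\bar z(\Lambda)\le1-c'$ with $c'=c'(b_+)>0$.

Next, modify $X$ on the half-disc $\{s\le\Lambda/2\}$: cut it off to a constant on the vertical axis, interpolate linearly to $(0,1)$ at $s=0$, and use $(0,1)$ for $s\le0$. The new map is admissible, so $X$ has energy $O(1/\Lambda)$ on this half-disc. By the Poincaré inequality, $X$ is close in $H^1$ to a constant on the rescaled half-disc $\{s\le1\}$. The boundary conditions on $A,A',N$, together with $z\ge0$, force this constant to approach $(0,1)$. Thus $\bar z(1)\to1$, which gives the required bound.

(iv) Pass to a subsequence with $b_k\to b$ and $a_k/b_k\to q$, and suppose that $bq=0$. For each scale $\rho_k\in\{1,b_k,a_k\}$, the maps $X_k(\rho_k\,\cdot)$ subconverge weakly in $H^1_{\rm loc}(P\setminus\{0,\infty\})$, and smoothly in the open half-plane. Each limit $Y$ has finite energy and satisfies the limiting side conditions. It is weakly conformal, since (2.2) gives $\rho_k^2\varphi_k(\rho_k\zeta)\to0$. The energies of limits at separated scales add up to at most $\liminf E$.

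Unfold each limiting polygon by $G$ as in §2. Identity (1.1) passes to the limit away from the vertices, which have zero capacity. So $Y$ is smooth by (R).

A limiting triangle unfolds to a disc. There $Y$ has zero boundary mean by equivariance, so $Q(Y)\ge1$ by Fourier expansion. We get a triangle at scale $1$ if $b=0$, and at scale $a_k$ if $q=0$. If $b=q=0$, we get a third at scale $b_k$. Then $\liminf E\ge3$, a contradiction.

If exactly one of $b,q$ vanishes, the limit at scale $b_k$ is a quadrilateral. Its sides are $L,A',N,A$ or $L,N,A,M$, and it unfolds to a connected surface with two boundary components. The map $Y$ has the same value at the two ends of $L$, namely $0$ in the first case and $(e^{i\alpha},0)$ in the second. By Rolle's theorem and conformality, $dY=0$ at an interior point of $L$. Hopf's lemma then forces the vertical component of $Y$ to vanish identically.

So $Y$ is a branched cover of $D$, of degree at least two. Together with the triangle, this again gives $\liminf E\ge3$. ∎

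## 5. Slit coordinates and model maps

Write $\tau=\sigma+i\theta$. For $T,\ell>0$, let $P_{T,\ell}$ be the union of three pieces:

* the *rectangle* $(-T,0]\times(0,2\alpha)$;
* the *lower arm* $[0,\ell)\times(0,\alpha)$;
* the *upper arm* $[0,\infty)\times(\alpha,2\alpha)$.

This is a pentagon with $O$ at $\sigma=+\infty$. The sides $A',N,A,M$ lie on $\theta=2\alpha$, $\sigma=-T$, $\theta=0$, $\sigma=\ell$ respectively. The side $L$ consists of both banks of the slit along $\theta=\alpha$.

Up to a unimodular factor, its Schwarz–Christoffel map satisfies
$$d\tau=\frac{K(1+\kappa\zeta)\,d\zeta}{\zeta\sqrt{(\zeta-a)(\zeta-b)(\zeta-1)}},\qquad K=\frac\alpha\pi\sqrt{ab},\tag{5.1}$$
where $\kappa>0$ and the integral of the right side over $(1,\infty)$ equals $\alpha$.

Conversely, for any $(a,b)\in\Omega$ this last condition determines a real number $\kappa$, continuously in $(a,b)$. If $\kappa>0$, following the boundary shows that (5.1) maps $P$ onto some $P_{T,\ell}$, with the tip of the slit at $\zeta=-1/\kappa$. Here $T>0$ because, by reflection, $\sigma$ cannot attain its minimum at the tip. Also
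$$\ell=\int_{1/\kappa}^\infty\frac{K(\kappa u-1)\,du}{u\sqrt{(u+a)(u+b)(u+1)}}.\tag{5.2}$$
Setting $\ell=0$ where $\kappa\le0$ makes $\ell$ a continuous function on $\Omega$.

**Fourier conventions.** Each of the three pieces unfolds in $S$ to flat cylinders of circumference $2\pi$, on which $G$ acts on $\theta$ as on $\arg w$. Let $\langle\cdot\rangle$ denote the average in $\theta$. The rectangle contributes $2\int\langle|\nabla X|^2\rangle d\sigma$ to $Q$, and each arm contributes $\int\langle|\nabla X|^2\rangle d\sigma$.

On the rectangle, $w$ has modes $e^{ij\theta}$ with $j\equiv1\pmod n$, and the frequencies of $z$ are multiples of $n$. On the arms, $j\equiv1\pmod{2n}$, and the frequencies of $z$ are odd multiples of $n$. The coefficients of $w$ are real. We call $e^{i\theta}$ the *principal mode*. The *amplitude* of a mode is its root mean square. We will use
$$\int_0^d(v'^2+\mu^2v^2)\ge\mu\tanh(\mu d)\,v(0)^2.\tag{5.3}$$

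**Model maps.** The relation $e^{n\tau}=\frac12(\xi-\xi^{-1})$ identifies $P_{\infty,\infty}$ with the first quadrant of the $\xi$-plane. There $A'=(0,1)$, $A=(1,\infty)$ and $L=i\mathbb R_+$. Define
$$h_\pm=\nu\int_1^\xi e^{\pm\tau}\frac{d\xi}\xi,\qquad 
\beta=\frac{\int_0^{\pi/2}\sin^{\nu}u\,du}{\int_0^{\pi/2}\sin^{-\nu}u\,du}=\frac{\Gamma(\frac{1+\nu}2)\Gamma(1-\frac\nu2)}{\Gamma(\frac{1-\nu}2)\Gamma(1+\frac\nu2)}.$$
The number $\beta<1$ increases with $n$. It equals $0.6150\ldots$ for $n=3$ and $0.7002\ldots$ for $n=4$. For real $p,t$ put
$$Y_{p,t}=p\big(e^\tau+h_++\beta\,\overline{h_-}\big)+te^{-\bar\tau}.$$

Integration along $|\xi|=1$ gives $h_+(i)+\beta\overline{h_-(i)}=0$. It follows that $Y_{p,t}$ maps each mirror into the required line. The holomorphic and antiholomorphic parts both have tangential derivative in that line, so the normal derivative is orthogonal to it. Near $O$ we have $d(e^\tau+h_+)=O(|\xi|^{1-\nu})d\xi$ and $dh_-=O(|\xi|^{\nu-1})d\xi$, so the energy there is finite. Thus $Y_{p,t}$ is a harmonic element of $\mathcal H_w$ on each truncation of $P_{\infty,\infty}$ used below.

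We need three expansions. They come from binomial series and the identity $\nu\,d\xi/\xi=e^{n\tau}(1+e^{2n\tau})^{-1/2}d\tau$. The mirror conditions exclude constant terms.

**(E1)** On $\sigma<0$, the principal coefficient is $pe^\sigma+te^{-\sigma}$. The other modes are proportional to $e^{\mu\sigma}$. Their amplitudes are at most $\beta|p|e^{\mu\sigma}/\mu$ for $\mu=(2j+1)n-1$, and at most $|p|e^{\mu\sigma}/\mu$ for $\mu=(2j+1)n+1$, where $j\ge0$.

**(E2)** On the lower arm, the principal coefficient is $2pe^\sigma+(t-\beta p)e^{-\sigma}$. The other modes have $\mu=2nj\pm1$ with $j\ge1$. They are proportional to $e^{-\mu\sigma}$, with amplitudes at most $|p|e^{-\mu\sigma}/(2\mu)$.

**(E3)** On $|\xi|>1$ write $\xi=2e^{n\tilde\tau}$. This region is a half-strip of height $\alpha$, to which the conventions for arms apply. We have $e^{-\tau}=e^{-\tilde\tau}(1-\xi^{-2})^{-\nu}$ and
$$d(e^\tau+h_+)=2e^{\tilde\tau}(1-\xi^{-2})^{\nu-1}d\tilde\tau,\qquad dh_-=e^{-\tilde\tau}(1-\xi^{-2})^{-\nu}d\tilde\tau .$$
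So the principal coefficient is $2pe^{\tilde\sigma}+(t-\beta p)e^{-\tilde\sigma}$, and the other modes are proportional to $e^{-\mu\tilde\sigma}$. On $|\xi|=2$ their amplitudes are at most
$$2(1-\nu)4^{-j}|p|/\mu\quad(\mu=2nj-1),\qquad \nu4^{-j}|t-\beta p/\mu|\quad(\mu=2nj+1).$$

## 6. The two main estimates

Let $\ell_*=\log(T_*\cosh T_*)=0.775\ldots$. Put $\ell_1=\frac12\log\frac52$ if $n=3$, and $\ell_1=\ell_*$ if $n\ge4$.

**Proposition 5.** *The number $U=\sup_{T>0}E(P_{T,\ell_1})$ satisfies $U<2.45$ if $n=3$, and $U<1+2/T_*$ if $n\ge4$.*

*Proof.* Let $x$ and $y$ be the averages of $\lambda$ over $M$ and $N$ in the metric $|d\tau|^2$. Then $E=x+2y$. We insert test functions into (2.1).

*A vertical test function.* The function $\varrho=(\xi+1)/(\xi-1)$ maps the quadrant onto half of the exterior of the unit disc, and $\varrho-\varrho^{-1}=2e^{-n\tau}$. So on $N$ we have $\nu\log|\varrho|\ge c:=\nu\operatorname{arcosh}e^{nT}$. The function $\min(\nu\log|\varrho|,c)\in\mathcal H_z$ has $Q\le2c$. Hence $2yc^2\le 2c$, that is,
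$$1/y\ge T+d(T),\qquad d(T)=\nu\log\big(1+\sqrt{1-e^{-2nT}}\big).\tag{6.1}$$

*Horizontal test functions.* For $\beta'\in\{1,\beta\}$ set
$$m=2e^\ell+(t-\beta')e^{-\ell},\quad m'=4e^\ell-m,\quad r=te^T+e^{-T},\quad r'=te^T-e^{-T}.$$
First take $\phi_t(\sigma)e^{i\theta}$, where
$$\phi_t=e^\sigma+te^{-\sigma},\qquad 2e^\sigma+(t-1)e^{-\sigma},\qquad(1+t)e^{-\sigma}\tag{6.2}$$
on the rectangle, the lower arm and the upper arm respectively. Integration by parts gives
$$xm^2+2yr^2\le mm'+2rr'+\varepsilon\tag{6.3}$$
with $(\beta',\varepsilon)=(1,0)$. Letting $t\to\infty$ shows that $y<1$.

Next take $Y_{1,t}$. From each non-principal mode on the rectangle, subtract the harmonic mode that has the same value on $N$ and vanishes on $\sigma=0$. Do the same on the lower arm, with $M$ in place of $N$. Green's formula gives (6.3) with $\beta'=\beta$ and
$$\varepsilon=2\sum_N\mu(1+\coth\mu T)c_\mu^2+\sum_M\mu(1+\coth\mu\ell)c_\mu^2,$$
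where the $c_\mu$ are the non-principal amplitudes on the indicated side. If $n=3$, $\ell=\ell_1$ and $e^{2T}\ge6$, then (E1) and (E2) give
$$\varepsilon\le\frac{2\beta^2}{35}+\sum_{\mu=4,8,10,\dots}\frac4{\mu(6^\mu-1)}+\sum_{\mu=5,7,11,\dots}\frac1{2\mu(2.5^\mu-1)}<0.024.$$

Now choose $t=e^{-2T}\frac{1+y}{1-y}$, so that $r'=yr$. Then (6.3) becomes
$$E\le2y-1+\frac{4e^{2\ell}}{2e^{2\ell}-\beta'+t}+\frac\varepsilon{m^2}.\tag{6.4}$$
By (6.1), $t\ge e^{2d(T)}\omega(y)$, where
$$\omega(y)=e^{-2/y}\frac{1+y}{1-y}.$$
For any constant $u\ge2$, the function $(u-2y)\omega(y)=e^{-2/y}(1+y)\big(2+\frac{u-2}{1-y}\big)$ is convex on $(0,1)$. Indeed, it is a product of positive, nondecreasing, convex functions.

*The case $n\ge4$.* Let $y_*=1/T_*=\tanh T_*$. Then $\omega(y_*)=1$ and $\omega'(y_*)=2e^{2\ell_*}$. So the convex function $(2+2y_*-2y)(2e^{2\ell_*}-1+\omega(y))$ attains its minimum $4e^{2\ell_*}$ at $y_*$. Equivalently,
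$$2y-1+\frac{4e^{2\ell_*}}{2e^{2\ell_*}-1+\omega(y)}\le1+2y_*\qquad(0<y<1).$$
The left side has limits below $2$ as $y\to0$ and as $y\to1$. Since $y<1$ and $d$ is increasing, (6.1) gives $1/y\ge T+d_0$ with $d_0>0$ independent of $T$. Hence $t\ge e^{2d_0}\omega(y)$, and (6.4) with $\beta'=1$ gives $U<1+2y_*$.

*The case $n=3$, $e^{2T}\le6$.* Here (6.4) with $\beta'=1$ gives
$$E\le2y-1+\frac{60(1-y)}{25-23y}<2.44,$$
because $46y^2-69.12y+26$ has negative discriminant.

*The case $n=3$, $e^{2T}\ge6$.* Take $\beta'=\beta<0.6151$. Then $e^{2d(T)}>1.586$ and $m^2>7.6$, so $\varepsilon/m^2<0.0032$. Consider the convex function
$$\Psi(y)=(3.446-2y)\big(4.3849+1.586\,\omega(y)\big).$$
At $y=0.724$ we have $\omega=0.39438\ldots$ and $\omega'/\omega=8.0187\ldots$. These give $\Psi>10.01$ and $|\Psi'|<0.005$ at that point. So $\Psi>10$ on $(0,1)$, and (6.4) gives $E\le2.446+0.0032<2.45$. ∎

Now let $e^{2T_0}=21$, and let $P_0$ be the pentagon $\{\sigma>-T_0,\ |\xi|<2\}\subset P_{\infty,\infty}$. Its side $N$ lies on $\sigma=-T_0$, and its side $M$ lies on $|\xi|=2$.

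**Proposition 6.** *We have $\ell(P_0)<\ell_1$. Moreover, $E(P_0)\ge2.46$ if $n=3$, and $E(P_0)\ge2.68$ if $n\ge4$.*

*Proof.* Suppose $\ell(P_0)>0$, and let $\sigma'$ be the real part of the slit coordinate of $P_0$. The function $\sigma'-\sigma$ is bounded, and extends by even reflection to a harmonic function on $S$. It is constant on $N$, with zero total flux through $N$. By Hopf's lemma it attains its minimum on $M$, where $\sigma\le\nu\log\frac54$. At the point of $L$ where $\sigma'=0$, it is nonpositive. Hence $\ell(P_0)\le\nu\log\frac54<\ell_1$.

For the energy bound, fix the constants
$$(x,y)=(1.6,\,0.43)\ \text{ if }n=3,\qquad (x,y)=(1.7,\,0.49)\ \text{ if }n\ge4.$$
Use the coordinate $\tau$ near $N$ and $\tilde\tau$ near $M$. It suffices to prove
$$B(Y):=Q(Y)-x\langle|Y|^2\rangle_M-2y\langle|Y|^2\rangle_N\ge0\quad\text{on }\mathcal H,$$
since then $E\ge x+2y$.

*Collars.* The collar $\{-T_0<\sigma<\frac12-T_0\}$ of $N$ lies in $\{|\xi|<1.05\}$. So it is disjoint from the collar $\{1.05<|\xi|<2\}$ of $M$, whose length exceeds $0.644\,\nu$. For a frequency $\mu$ on a collar of length $d$, put $\mu'=\mu\tanh(\mu d)$. Write $\lambda=x$ on $M$ and $\lambda=y$ on $N$.

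Let $Y$ be harmonic, with a mode of amplitude $c$ on the boundary that decays at rate $\mu$ towards the boundary. Let $v$ have coefficient $v_\mu$ in the same mode, and suppose $\mu'>\lambda$. By Green's formula and (5.3), this mode contributes to $B(Y+v)$ at least
$$-(\mu+\lambda)(c^2+2cv_\mu)+(\mu'-\lambda)v_\mu^2\ge-W_\mu c^2,\qquad W_\mu=\frac{(\mu+\lambda)(\mu+\mu')}{\mu'-\lambda}.\tag{6.5}$$
On $N$ the contribution is doubled. The weights satisfy the following bounds.

* On $N$, for $\mu\ge2$, we have $\mu'/\mu>0.7615$ and $\lambda/\mu\le0.245$. So $W_\mu\le4.25\mu$.
* On $M$, for $\mu\ge2n-1$, we have $\mu'/\mu>0.79$ and $\lambda/\mu\le0.32$. So $W_\mu\le5.03\mu$.

*The horizontal part.* The principal coefficients of $Y_{p,t}$ on $M$ and $N$ are $m=(2-\beta)p+t$ and $r=pe^{-T_0}+te^{T_0}$. The map $(p,t)\mapsto(m,r)$ is invertible. So every element of $\mathcal H_w$ has the form $Y_{p,t}+v$, where $v$ has no principal mode on $M$ or $N$. The principal modes contribute
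$$4p^2-(t-\beta p)^2-xm^2+2(21t^2-p^2/21)-2yr^2 .$$
By (6.5), (E3) and (E1), the other modes cost at most the sum of the three terms
$$20.12\,\frac{(1-\nu)^2}{2n-1}\log\tfrac{16}{15}\cdot p^2\le0.1155\,p^2,$$
$$5.03\,\nu^2\sum_{j\ge1}16^{-j}(2nj+1)\Big(t-\frac{\beta p}{2nj+1}\Big)^2\le0.28\,t^2-\delta pt+0.0054\,\beta^2p^2,$$
$$8.5\Big(\beta^2\sum_{\mu\ge2}\frac{21^{-\mu}}\mu+\sum_{\mu\ge4}\frac{21^{-\mu}}\mu\Big)p^2\le(0.0102\,\beta^2+0.0001)\,p^2,$$
where $\delta=10.06\,\beta\nu^2/15\in(0,0.08)$. Hence $B\ge c_1p^2-(c_2-\delta)pt+c_3t^2$, with
$$c_1=3.884-1.016\beta^2-x(2-\beta)^2-\tfrac2{21}(1+y),$$
$$c_2=2x(2-\beta)-2\beta+4y,\qquad c_3=42(1-y)-x-1.28 .$$
For $\beta\in[0,1]$, $c_1$ is increasing, while $c_2$ is decreasing and exceeds $\delta$. We obtain:

| | $\beta\ge$ | $c_1\ge$ | $c_2\le$ | $c_3$ |
|---|---|---|---|---|
| $n=3$ | 0.615 | 0.294 | 4.922 | 21.06 |
| $n\ge4$ | 0.7 | 0.371 | 4.98 | 18.44 |

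In both rows $4c_1c_3>c_2^2$. So $B\ge0$ on $\mathcal H_w$.

*The vertical part.* Let $\rho_j=\frac{nj+x}{nj-x}\le\frac{23}7$, and put
$$Z=\nu\operatorname{Re}\Big(\log\frac{\xi+1}{\xi-1}+2\sum_{j\text{ odd}}\frac{\rho_j}j\Big(\frac\xi4\Big)^j\Big).$$
This is a harmonic element of $\mathcal H_z$. Expanding the logarithm in powers of $1/\xi$ shows that $\partial_\eta Z=xZ$ on $M$.

Near $\xi=1$, the function $Z+\sigma$ is the real part of a holomorphic function of $e^{n\tau}$. So $\langle\partial_\eta Z\rangle_N=1$, and
$$\bar Z:=\langle Z\rangle_N=T_0+\nu\Big(\log2+2\sum_{j\text{ odd}}\frac{\rho_j}{j4^j}\Big).$$
This gives $\bar Z<2.3063$ for $n=3$ and $\bar Z<2.01$ for $n\ge4$. In both cases $y\bar Z<0.992$ and $\bar Z>1.5$. Also
$$\partial_\sigma Z=\operatorname{Re}\frac{-1+2e^{n\tau}\sum_{j\text{ odd}}\rho_j(\xi/4)^j}{\sqrt{1+e^{2n\tau}}}.$$
On $N$ we have $|e^{n\tau}|<0.0104$ and $|\xi|<1.011$, so $|\partial_\sigma Z+1|<0.02$. The nonconstant modes of $Z$ on $N$ therefore satisfy $\sum\mu^2c_\mu^2<0.0004$. Hence $\sum W_\mu c_\mu^2<0.001$.

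Write an element of $\mathcal H_z$ as $pZ+v$ with $\langle v\rangle_N=0$. On $M$ the terms involving $Z$ vanish, and every frequency of $v$ has $\mu'\ge n\tanh0.644>x$. So (6.5) gives
$$B(pZ+v)\ge2p^2\big(\bar Z(1-y\bar Z)-0.001\big)\ge0.\qquad∎$$

## 7. Proof of parts 1–3 of the Theorem

By Propositions 5 and 6, $E(P_0)>U$ and $\ell(P_0)<\ell_1$. Also $U<3$.

We need a second high point. As $T\to0$ and $\ell\to\infty$, we have $\liminf E(P_{T,\ell})\ge3$. To see this, we may assume the energies are bounded. Then the traces of $X$ on $N$ and on $\sigma=0$ differ by $O(\sqrt T)$ in $L^2$, so $\langle|X|^2\rangle\to1$ at the base of each arm. All frequencies on the arms are at least $1$. By (5.3), the upper arm and each half of the lower arm contribute at least $1-o(1)$.

So we may fix $P_1\in\Omega$ with $E(P_1)>U$ and $\ell(P_1)>\ell_1$.

**The mountain pass.** Let $c=\sup_\gamma\min_\gamma E$, where $\gamma$ runs over the paths in $\Omega$ from $P_0$ to $P_1$. Every such path meets $\{\ell=\ell_1\}$. With Lemma 4(i), this gives $1<c\le U$.

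By Lemma 4(ii), choose $b_+<1$ such that $E<(1+c)/2$ for $b>b_+$. Take $q_+$ as in Lemma 4(iii), large enough that $P_0$ and $P_1$ lie in
$$\mathcal K=\{b\le b_+,\ a\le q_+b\}.$$
On $\{b\le b_+\}$, decreasing $a$ to $\min(a,q_+b)$ does not decrease $E$. So there are nearly optimal paths inside $\mathcal K$.

In the coordinates $(\log a,\log b)$, the set $\mathcal K$ is closed and has positive distance from the complement of $\Omega$. The usual deformation argument gives a sequence whose distance from $\mathcal K$ tends to $0$, and along which $E\to c$ and $|aE_a|+|bE_b|\to0$. Otherwise a cut-off gradient flow would lift a nearly optimal path above the level $c$, with its ends fixed.

Lemma 4(iv) now yields a critical point at level $c$. Lemma 2 and Proposition 3 give a surface $\Sigma_g$ of area $\pi c\le\pi U$.

**The local maximum.** The set $\mathcal O=\{E>U,\ \ell<\ell_1\}$ contains $P_0$. It is open, and it is closed in $\{E>U\}$. Take a maximising sequence for $E$ in $\mathcal O$ with $E\ge E(P_0)$. Decreasing $a$ as above keeps it in $\mathcal O$, so we may assume that it lies in $\mathcal K$ and that $b_k\to b$.

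Suppose $a_k\to0$. In (5.1) we then have $K\to0$ and $K\kappa\to k_0\in(0,\infty)$, so these pentagons have the form $P_{T_k,\ell_k}$. By (5.2),
$$\ell_k\to k_0\int_0^\infty\frac{du}{\sqrt{u(u+b)(u+1)}}.$$
Since $\ell_k<\ell_1$, we must have $b>0$. The length $T_k+\ell_k$ of $A$ tends to $k_0\int_b^1(u(u-b)(1-u))^{-1/2}du$. These two limits are the lengths of opposite sides of a Schwarz–Christoffel rectangle, so $T_k\to0$.

Now consider the horizontal map equal to $e^{-\sigma+i\theta}$ on the upper arm and to $e^{i\theta}$ elsewhere. It is admissible and gives $E\le1+\ell_k+2T_k<2$ for large $k$, a contradiction.

So $E$ attains its maximum over $\mathcal O$. This critical point gives a surface $\Sigma_g'$ of area at least $\pi E(P_0)>\pi U$. Parts 1–3 follow.

## 8. Proof of part 4

For large $n$ we replace $\Sigma_g$ by the surface of a critical point whose location we can control. It will again have area below $|D|+|C|$, so parts 1–3 are unaffected. Put $e_n(T,\ell)=E(P_{T,\ell})$.

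**Critical points of $e_n$.** Stretching the rectangle and the lower arm shows, as in Lemma 2, that $e_n$ is $C^1$, with
$$T\partial_Te_n=2\int_{-T}^0\langle|X_\theta|^2-|X_\sigma|^2\rangle\,d\sigma,\qquad\ell\,\partial_\ell e_n=\int_0^\ell\langle|X_\theta|^2-|X_\sigma|^2\rangle\,d\sigma.\tag{8.1}$$
The integrands do not depend on $\sigma$, because the Hopf differential is holomorphic. So at a critical point of $e_n$, the function $\varphi$ vanishes somewhere inside $N$ and somewhere inside $M$. But $\zeta(\zeta-a)(\zeta-b)(\zeta-1)\varphi$ has degree at most one. Hence $\varphi\equiv0$, and Proposition 3 applies.

**The limit function.** For $(T,\ell)$ near $(T_*,\ell_*)$, put $y=1/T$ and $t=\omega(y)$. Define $m,m',\phi_t$ as in §6 with $\beta'=1$, and put $x=m'/m$. Let
$$\phi^0=\phi_t/m,\qquad z^0=\sqrt{1-\phi^0(-T)^2}\;\frac{\max(-\sigma,0)}T,\qquad X^0=(\phi^0e^{i\theta},z^0).$$
The square root is positive, since $\phi^0(-T)=1/T_*$ at $(T_*,\ell_*)$. The map $X^0$ is admissible for every $n$ and is not harmonic. Therefore
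$$e_n<Q(X^0)=x+2y=2y-1+\frac4{2+(\omega(y)-1)e^{-2\ell}}=:e_\infty .$$
On the line $y=y_*$ we have $e_\infty\equiv1+2y_*$ and $\partial_ye_\infty=2-2e^{2(\ell_*-\ell)}$. So $(T_*,\ell_*)$ is a nondegenerate saddle of $e_\infty$.

The functions $\phi^0$ and $z^0$ are ground states of the one-dimensional form $Q-x\phi(\ell)^2-2y(\phi^2+z^2)(-T)$. So $X^0$ is the unique minimiser among admissible maps $(\phi e^{i\theta},z)$ in which $\phi,z\ge0$ depend only on $\sigma$ on each piece.

**Convergence of minimisers.** Let $(T_n,\ell_n)\to(T,\ell)$ in this neighbourhood, and let $X_n$ be the minimisers. On each of the four cylinders of $S$, write $X_n$ as the sum of the principal mode of $w$, the mean of $z$, and a remainder. The remainder has frequencies at least $n-1$. By (5.3), its root mean square on every cross-section is $O(n^{-1/2})$.

So the first two terms satisfy the matching conditions at $\sigma=0$ and the boundary constraints up to $o(1)$. Their coefficients on $P$ are nonnegative, since $w(P)\subset V$ and $z\ge0$. Any weak limit is therefore a competitor in the one-dimensional problem, with energy at most $e_\infty$. It must be $X^0$, and no energy is lost.

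Thus, after rescaling lengths, $X_n\to X^0$ strongly in $H^1$ on each cylinder. By (8.1), $e_n\to e_\infty$ in $C^1$ near $(T_*,\ell_*)$.

**Conclusion.** Choose Morse coordinates in which $e_\infty=1+2y_*+u^2-v^2$. Let $\chi\ge0$ be a cutoff supported in this chart and equal to $1$ near the origin. On $\mathbb R^2$ consider
$$\tilde e_n=1+2y_*+u^2-v^2+\chi\,(e_n-e_\infty).$$
It satisfies the Palais–Smale condition, and its maximum on $\{u=0\}$ is below $1+2y_*$. For large $n$, the mountain pass theorem for $-\tilde e_n$ between $(\pm1,0)$ gives a critical point of $\tilde e_n$ with value below $1+2y_*$. By the $C^1$ convergence these points tend to the origin. So for large $n$ they are critical points of $e_n$. Let $\Sigma_g$ be the corresponding surfaces.

At $(T_*,\ell_*)$ we have $t=1$. There $X^0$ equals $e^{-\ell_*}(e^{i\theta}\cosh\sigma,-\sigma)$ on the rectangle, $(e^{\sigma-\ell_*+i\theta},0)$ on the lower arm, and $(e^{-\sigma-\ell_*+i\theta},0)$ on the upper arm. On the four cylinders it parametrises $C\cup D$ with multiplicity one. Strong $H^1$ convergence of parametrisations implies convergence of the associated varifolds, so $\Sigma_g\to D\cup C$. ∎
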